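# Uniform rationality and flexibility after stabilization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gromov asked whether every smooth rational variety X is covered by open subsets of affine space. We prove that X×A² always is. We deduce a positive answer, without the factor A², for rational almost homogeneous varieties of reductive groups with no factor of type A₁. A global version of the method shows that a normal affine variety with a dense orbit of a connected linear group, special generic stabilizer and only constant units becomes flexible after multiplication by an affine space. No bound on the complexity is needed.

## 1. Introduction

Varieties are irreducible and defined over an algebraically closed field K. The characteristic is zero, except in Theorem A and Lemmas 1 and 2, where it is arbitrary.

An affine variety X is *flexible* if the tangent space at each smooth point is spanned by values of locally nilpotent derivations (LNDs) of K[X]. In dimension at least 2, this is equivalent to transitivity, and to infinite transitivity, on X_reg of the group SAut(X) generated by all G_a-actions [1, Theorem 0.1]. We call X *stably flexible* if X×A^N is flexible for some N. A variety is *uniformly rational* if each point has a neighbourhood isomorphic to an open subset of affine space.

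We study two problems.

**Problem 1** ([2]; see also [12, Problem 5.7], [21]). Which normal affine varieties with a dense orbit of a linear algebraic group are flexible?

**Problem 2** (Gromov [14, §3.5]; see [8]). Is every smooth rational variety uniformly rational?

The smooth locus of a flexible rational variety is uniformly rational, so Problem 2 is a local obstacle to Problem 1.

### Previous results

For Problem 1, constancy of units is necessary, because LNDs kill units. Gaifullin and Shafarevich [13] proved it sufficient for normal horospherical varieties with a dense orbit, and for smooth almost homogeneous varieties of reductive groups. Shafarevich [21] proved it sufficient for all spherical varieties; see also [4]. Normal almost homogeneous SL₂-threefolds are treated in [1]. Flexibility of certain products has been studied in [23] and [24]. I know of no general result for singular varieties of arbitrary complexity with boundary divisors, even after stabilization.

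For Problem 2, the answer is positive for surfaces, spherical varieties and torus actions of complexity one [16]. Uniform rationality is preserved by blow-ups with smooth centres [7, 8, 14]. The strongest general result I know is Banecki's [5]: on a smooth retract rational variety, each point has a neighbourhood that is a *retract* of an open subset of affine space.

### New results

**Theorem A.** *Let X be a smooth variety and r ≥ 2. If X×A^r is rational, then it is uniformly rational.*

Thus X×A² and X×P² are uniformly rational for every smooth rational X, and every smooth stably rational variety is stably uniformly rational. For stably rational varieties, this replaces Banecki's retraction by a product decomposition.

A group action can supply the two extra directions.

**Theorem B.** *Let G be a connected reductive group with no simple factor of type A₁. Every smooth rational G-variety with a dense orbit is uniformly rational.*

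The next theorem is the global counterpart of Theorem A.

**Theorem C.** *Let X be a normal affine variety with K[X]^× = K^×, acted on by a possibly trivial torus T. Suppose X has a T-stable open subset equivariantly isomorphic to T×A^m, where T acts by translation on the first factor. Then X is stably flexible.*

This applies to every normal affine variety containing an affine space as an open subset. It also applies to the cone Spec ⊕_{k≥0} H⁰(Y,L^k) for any ample L on a normal projective variety Y containing an open affine space. One example is the cone over a smooth cubic surface, which itself has no nontrivial G_a-action [10].

Call a linear algebraic group H *special* if it is connected and the derived group of H/R_u(H) is a product of groups SL_k and Sp_{2k}. By Grothendieck's classification this agrees with Serre's notion. The trivial group and all connected solvable groups are special.

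**Theorem D.** *Let G be any connected linear algebraic group. Let X be a normal affine G-variety with a dense orbit G/H, where H is special. Then X is stably flexible if and only if K[X]^× = K^×.*

In particular, every normal affine embedding of a semisimple group, equivariant for left translations, is stably flexible.

Stabilization cannot be omitted from Theorems C and D: the non-flexible Danielewski surface in [13, Example 2] satisfies their hypotheses. We do not settle Problem 2 for X itself or for X×A¹, nor Problem 1 without stabilization. Section 6 shows that removing the hypothesis on H would solve the Beckmann–Black lifting problem over all fields containing ℂ.

Both main proofs rescale the extra coordinates by functions vanishing on a bad divisor. Near that divisor, a given map then agrees to high order with a general linear projection, which is easy to control.

## 2. A projection lemma

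The following is a variant of the presentation lemmas of Lindel [17] and Gabber.

**Lemma 1.** *Let Q ⊂ A^e be a closed subvariety of dimension n ≥ 1, and let Q° ⊂ Q be smooth and open. Let D ⊂ Q be reduced and closed, of pure dimension n−1, with D∩Q° dense in D. Fix q ∈ D∩Q°.*

*A general linear map A^e → A^n restricts to a finite map φ: Q → A^n with the following property. There is a closed set Z ⊂ A^n of codimension at least 2, not containing φ(q), such that for D₀ = D∖φ⁻¹(Z):*

*(a) D₀ ⊂ Q°, and φ is étale along D₀;*

*(b) φ maps D₀ isomorphically onto φ(D)∖Z;*

*(c) if θ is a reduced equation of the hypersurface φ(D), then θ∘φ generates the ideal of D at each point of D₀.*

*Proof.* Fix p ∈ D∩Q°. A general φ is finite, by Noether normalization, and étale at p. Moreover, p is the only point of D over φ(p). Indeed, the directions of secants from p to D form a subset of P^{e−1} of dimension at most n−1, while the projectivized kernel of the linear map has codimension n.

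Impose these conditions at q and at one point p_i ∈ Q° of each component of D. Let Z be the union of two closed sets:

- the image of the points of D at which (a) fails;
- the support of the cokernel of O_{A^n} → φ_*O_D.

The fibres of φ|_D over φ(q) and φ(p_i) are single reduced points. By Nakayama's lemma, Z misses φ(q) and all φ(p_i). So Z lies in φ(D) and contains none of its components. This gives the codimension bound, (a) and (b).

At a point of D₀, the map φ identifies the completed local rings of Q and A^n. By (b), it identifies the completed ideals of D and φ(D). Faithful flatness of completion gives (c). ∎

## 3. Uniform rationality

Let F/K be a function field of transcendence degree n. Call f ∈ F^m *generating* if F = K(f₁,…,f_m). Such a tuple is an F-point of A^m. Call two generating tuples f and g *equivalent* if some birational self-map of A^m is a local isomorphism at f and sends f to g.

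The next lemma is a form of the theorem of Mella and Polastri [18]. We include a short proof.

**Lemma 2.** *If m ≥ n+2, any two generating tuples are equivalent.*

*Proof.* Two moves preserve the equivalence class.

1. We may apply an element of GL_m(K).
2. If f₁,…,f_{m−1} already generate F, we may replace f_m by any element of F. This is done by a shear y_m ↦ y_m + ρ(y₁,…,y_{m−1}), with ρ a rational function defined at (f₁,…,f_{m−1}).

Fix a separating transcendence basis e₁,…,e_n of F and a primitive element e_{n+1} over it. Suppose the tuple has the form (e₁,…,e_i,f_{i+1},…,f_m), where 0 ≤ i ≤ n. The differentials of its entries span Ω_{F/K}. After reordering the f's, the first n entries therefore form a separating transcendence basis.

By the primitive element theorem, after a K-linear change of f_{n+1},…,f_m, the first n+1 entries generate F. Since m ≥ n+2, we may replace f_m by e_{i+1} and move it to position i+1.

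By induction, and then by the second move, every generating tuple is equivalent to (e₁,…,e_{n+1},0,…,0). ∎

### Proof of Theorem A

Put n = dim X, which we may assume positive, and m = n+r. By translation, it suffices to treat a point (x,0). Let R = O_{X,x} and F = K(X). Let s = (s₁,…,s_r) be the coordinates on A^r.

A smooth variety is locally an open subset of a hypersurface. So we may assume that X is locally closed in A^m. Let j ∈ R^m be the tuple of coordinate functions.

We will construct m generators of the field F(s) that are local coordinates at (x,0). We repeatedly use that a substitution s ↦ As, with A ∈ GL_r(F), is an automorphism of F(s).

**Step 1. A generic tubular neighbourhood.** Choose a birational map Φ: X×A^r ⇢ A^m, viewed as a tuple Φ(s) ∈ F(s)^m. After a general constant translation of s, it is a local isomorphism at the generic point of X×{0}. Then Φ(0) is a generating tuple for F. By Lemma 2, we may also assume Φ(0) = j. Write

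$$\Phi(s)=j+\Lambda s+(\text{terms of order}\ge2\text{ in }s),\qquad \Lambda\in \mathrm{Mat}_{m\times r}(F).$$

Let 𝒩 be the normal module of X in A^m at x, a free quotient of R^m of rank r. The Jacobian of Φ is invertible at the generic point of X×{0}, so Λ induces an isomorphism F^r → 𝒩⊗F. After a substitution s ↦ As, it maps R^r onto 𝒩.

Write Φ_i = a_i(s)/b_i(s), where a_i,b_i ∈ F[s], b_i(0) = 1 and a_i(0) = j_i. The ring R is factorial. Choose a nonzero squarefree h in its maximal ideal, and an integer c ≥ 0, such that h^c clears the denominators of all coefficients of the a_i and b_i. After substituting s ↦ h^c s, we have

$$a_i,b_i\in R[s],\qquad b_i(0)=1,\qquad \Lambda:R^r\xrightarrow{\ \sim\ }h^c\mathcal N. \tag{1}$$

**Step 2. Approximating X by a graph.** Apply Lemma 1 to the closure Q of X, with Q° = X and q = x. Take for D the union of the prime divisors through x on which h vanishes.

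Make a linear change of coordinates of A^m so that φ is the projection to the first n coordinates. The conditions (1) persist. Write j = (j′,j″) ∈ R^n×R^r, and view R₀ = O_{A^n,φ(x)} as a subring of R through j′.

By Lemma 1, the map j′ is étale at x, the element θ(j′) generates hR, and R = R₀+hR. Iterating R = R₀+θ(j′)R gives R = R₀+h^kR for all k. Put M = c+2, and choose ρ ∈ R₀^r such that

$$j''\equiv\rho(j')\pmod{h^{2M}}. \tag{2}$$

The matrix ν₀ = (−∂j″/∂j′ | I_r) defines a map R^m → R^r that identifies 𝒩 with R^r. By (1),

$$\nu_0\Lambda=h^cC\quad\text{for some }C\in \mathrm{GL}_r(R).$$

Differentiating (2) shows that ν = (−dρ(j′) | I_r) is congruent to ν₀ modulo h^{2M−1}.

**Step 3. The new coordinates.** Put

$$(y,z)=\Phi(h^Ms),\qquad w=\frac{z-\rho(y)}{\theta(y)^{M+c}},$$

where y has n entries and z has r entries. Then K(y,w) = K(y,z) = F(s).

Let 𝒪 be the local ring of X×A^r at (x,0). By (1), the entries of y and z lie in 𝒪, and

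$$(y,z)\equiv j+h^M\Lambda s\pmod{h^{2M}\mathcal O}.$$

Since M ≥ 2, it follows that θ(y) = εh for a unit ε of 𝒪. Taylor's formula and (2) give

$$z-\rho(y)\equiv h^M\nu\Lambda s\equiv h^{M+c}Cs\pmod{h^{2M}\mathcal O}.$$

Since 2M = M+c+2, the entries of w lie in 𝒪, and

$$y\equiv j',\qquad w\equiv\varepsilon^{-M-c}Cs\pmod{h^2\mathcal O}.$$

The element h² lies in the square of the maximal ideal of 𝒪. So (y,w) is regular and étale at (x,0). It is also birational. By Zariski's Main Theorem, it is an open embedding near (x,0). ∎

### Proof of Theorem B

We use the local structure theorem ([9]; [22, Theorem 4.7]). Let Y be a closed G-stable subvariety of a normal G-variety X. Then there are a parabolic subgroup P = P_u⋊L and an affine, locally closed, L-stable subvariety Σ ⊂ X such that:

- the action map P_u×Σ → X is an open embedding;
- Σ meets Y, and [L,L] acts trivially on Σ∩Y.

Fix x ∈ X and let Y be the closure of Gx. The open set P_u×Σ meets Gx. After translating by G, it suffices to show that this open set is uniformly rational.

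If P ≠ G, then dim P_u ≥ 2, because G has no factor of type A₁. The variety P_u is an affine space and Σ is smooth, so Theorem A applies.

If P = G, then Σ is a smooth affine G-variety with a dense orbit. By Luna's slice theorem, it is a vector bundle over its unique closed orbit [19, Theorem 6.7]. That orbit lies in Σ∩Y, so [G,G] acts trivially on it and it is a torus. A vector bundle over a torus is uniformly rational. ∎

## 4. Stable flexibility

We use three known results.

**(QSL)** Vector bundles on affine space over any field are trivial (Quillen–Suslin). For a smooth affine variety S, every vector bundle on S×A^l is pulled back from S (Lindel [17]).

**(As)** Let Y → W be a flat morphism of affine varieties. Suppose its fibre over every scheme point y is A^N over κ(y). Then, for some l, the variety Y×A^l is W-isomorphic to a vector bundle over W×A^l (Asanuma [3, Theorem 3.4]).

**(Ti)** Let a torus T act effectively on a normal affine variety X with K[X]^× = K^×. If T and SAut(X) generate a group acting transitively on X_reg, then SAut(X) is transitive on X_reg ([21, §4], where the proof is credited to Timashev; compare [13, Lemma 5]).

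First we show that after stabilization, LNDs may be constructed on any affine open subset, principal or not.

**Lemma 3.** *Let X be an affine variety, V ⊂ X an affine open subset, ∂ an LND of K[V], and x ∈ V. For some N there is an LND δ on X×A^N such that δ(x,0) projects to ∂(x) ∈ T_xX.*

*Proof.* Let a₁,…,a_k generate the ideal of X∖V. Choose c_i ∈ K[V] with Σa_ic_i = 1. In variables s₀,…,s_k, put

$$t=\sum_{i=1}^k a_is_i,\qquad s_i'=s_i+c_i(s_0-t)\quad(1\le i\le k).$$

Then s₀ = Σa_is_i′ and s_i = s_i′−c_i(s₀−t). Hence

$$K[V][s_0,\dots,s_k]=K[V][t,s_1',\dots,s_k'].$$

Extend ∂ to an LND of this ring killing t and all s_i′.

The open set {t ≠ 0} of X×A^{k+1} lies in V×A^{k+1}, so K[V][s] ⊂ K[X][s][1/t]. For large M, the LND t^M∂ therefore preserves K[X][s]. At a point (x,s) with t = 1, its value projects to ∂(x). Conjugate by a translation to move this point to (x,0). ∎

The main work is the following proposition.

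**Proposition 4.** *Let X be a normal affine T-variety with a T-stable open subset U ≅ T×A^m as in Theorem C, and let x ∈ X_reg. Then T_xX is spanned by the tangent space to Tx and the projections of vectors δ(x,0), where δ runs over the LNDs of all the varieties X×A^N.*

*Proof.* If x ∈ U, this follows from Lemma 3. Assume x ∉ U. Since U is affine, X∖U has pure codimension one. Since X is normal, each component of X∖U meets X_reg.

**Step 1. Making the action free near the point.** Write T = G_m^d. Let T act on X′ = X×A^d×A^d by

$$t\cdot(\xi,w,w')=(t\xi,\ tw,\ t^{-1}w').$$

Put x′ = (x,1,1), U′ = U×A^{2d} and D′ = X′∖U′. Then U′ ≅ T×A^n equivariantly, where n = m+2d.

Let π: X′ → Q = X′//T be the quotient, and put f = ∏w_iw_i′ ∈ K[Q]. The map (ξ,w,w′) ↦ (w, w⁻¹ξ, ww′) gives

$$X'_f\cong T\times Q_f,\qquad Q_f\cong X\times\mathbb G_m^d.$$

So dim Q = n. Put Q° = X_reg×G_m^d, D = π(D′) and q = π(x′). The set D is closed, because D′ is closed and T-stable. Over Q_f we have D′ = π⁻¹(D). Since D′∩π⁻¹(Q°) is dense in D′, the set D∩Q° is dense in D, and D has pure dimension n−1.

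Lemma 1 now provides φ: Q → A^n, a closed set Z and an equation θ.

Choose a general vector v ∈ K^n. Since dim Z ≤ n−2, the projection A^n → A^{n−1} along v is finite on Z, and the line φ(q)+Kv misses Z. Hence φ(q) has a neighbourhood

$$W=S\times\mathbb A^1\subset\mathbb A^n\smallsetminus Z,$$

where S ⊂ A^{n−1} is affine and open, and the lines {pt}×A¹ have direction v.

Put Δ = φ(D)∩W and D_W = D∩φ⁻¹(W). Then D_W ⊂ Q°, and φ: D_W → Δ is an isomorphism.

**Step 2. Perturbing the projection.** Let I ⊂ K[X′] be the radical ideal of D′. Choose T-semi-invariant generators a₁,…,a_k of I². Put N = nk and E = X′×(A^n)^k = X′×A^N. Define

$$\sigma:E\to\mathbb A^n,\qquad \sigma(\xi,s_1,\dots,s_k)=\varphi\pi(\xi)+\sum_i a_i(\xi)s_i.$$

Let T act on each vector s_i by the character that makes a_is_i invariant. Then σ is T-invariant.

The set E_W = σ⁻¹(W) is affine. Put E₀ = E_W∩(D′×A^N). Since σ = φπ on D′×A^N, we have

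$$E_0=\pi^{-1}(D_W)\times\mathbb A^N\cong T\times\Delta\times\mathbb A^N, \tag{3}$$

and σ restricts to the projection onto Δ.

Along E₀, the variety E and the map φπ are smooth, and θ∘φπ generates I by Lemma 1(c). Now σ ≡ φπ modulo I². Therefore dσ = d(φπ) along E₀, so σ is smooth there. For the same reason, θ∘σ generates I near E₀.

Thus the Cartier divisor σ⁻¹(Δ) is a scheme-theoretic disjoint union E₀ ⊔ E₁. In particular, E₁ is an effective Cartier divisor on E_W. Its complement

$$\Omega=E_W\smallsetminus E_1$$

is affine and T-stable, and contains (x′,0).

**Step 3. The fibres of Ω → W.** Every point of Ω lies in E₀ or in U′×A^N. So T acts freely on Ω. Also σ is smooth on Ω, because at each point of U′ some a_i is nonzero. By Luna's slice theorem, Ω → Y = Ω//T is a T-torsor. Hence Y → W is a smooth morphism of affine varieties.

Let y be a scheme point of W. If y ∈ Δ, the fibre of Y over y is A^N over κ(y), by (3).

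If y ∉ Δ, the fibre of Ω is the whole fibre of σ, and it lies in U′×A^N. Using the slice {1}×A^n ⊂ U′, we identify the fibre of Y with

$$\Big\{(u,s)\in\mathbb A^n\times\mathbb A^N:\ \sum_i a_i(u)s_i=y-\varphi\pi(u)\Big\}$$

over κ(y). The a_i have no common zero on this slice. So the fibre is a torsor under a vector bundle of rank N−n on A^n. The torsor is trivial because its base is affine, and the bundle is trivial by (QSL). This fibre is again A^N over κ(y).

**Step 4. Lifting the direction v.** By (As), some Y×A^l is W-isomorphic to a vector bundle over S×A^{l+1}. By (QSL), after shrinking S around the image of φ(q), we get a W-isomorphism

$$Y\times\mathbb A^l\cong W\times\mathbb A^{N+l}.$$

This variety has trivial Picard group, so every T-torsor on it is trivial. Hence, over W,

$$\Omega\times\mathbb A^l\cong T\times S\times\mathbb A^1\times\mathbb A^{N+l}.$$

Translation along A¹ gives an LND ∂ on Ω×A^l with dσ(∂) = v.

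Let ξ_v ∈ T_{x′}X′ be the projection of ∂(x′,0,0). Since dσ = d(φπ) along E₀, we have d(φπ)(ξ_v) = v. The kernel of d(φπ) at x′ is the tangent space to Tx′. Letting v run through a basis of general vectors, we see that the ξ_v and this tangent space span T_{x′}X′.

Now project to T_xX. Each Ω×A^l is an affine open subset of the product of X with an affine space. By Lemma 3 and a translation, the projection of ξ_v is realized by a global LND after further stabilization. ∎

### Proof of Theorem C

For fixed N, consider the set of x ∈ X_reg at which the spanning statement of Proposition 4 holds using only LNDs of X×A^N. These sets are open and increase with N. They cover X_reg, so one of them equals X_reg.

Fix such an N ≥ 2, and let T act on the first factor of X×A^N. Translations of A^N come from LNDs. So at every smooth point of X×A^N, the tangent space is spanned by values of LNDs and the tangent space to the T-orbit.

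The group generated by T and SAut(X×A^N) therefore has open orbits on the irreducible smooth locus, and hence is transitive on it. By (Ti) and [1, Theorem 0.1], X×A^N is flexible. ∎

## 5. Proof of Theorem D

The condition on units is necessary because LNDs kill units. Assume it holds. We will find a G-module V such that X×V satisfies the hypotheses of Theorem C.

By a *tower* we mean a composition of torsors under vector bundles. By (QSL), the total space of a tower over an affine space is an affine space.

A subgroup is *observable* if each of its finite-dimensional modules is a submodule, or equivalently a quotient, of a finite-dimensional module of the ambient group. This property is transitive. It holds exactly when the homogeneous space is quasi-affine [6].

**Step 1. Reduction to a solvable stabilizer.** Consider data consisting of:

- a G-module V and a nonempty G-stable open set O ⊂ X×V;
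- a special observable subgroup H₁ ⊂ G;
- a G-equivariant tower O → G/H₁.

Such data exist: take V = 0, O = G/H and H₁ = H. Choose them with dim H₁ minimal. We claim that H₁ is solvable.

Suppose not. Let L = H₁/R_u(H₁). Its derived group L′ has a factor SL_k with k ≥ 2, or Sp_{2k}. Let M be the standard module of that factor. It extends to L: extend the character by which Z(L)°∩L′ acts to the torus Z(L)°. So M is an H₁-module, and L′ is transitive on M∖{0}.

Let H₂ ⊂ H₁ be the stabilizer of a nonzero vector μ. The group L′_μ is the product of the other factors of L′ with an extension of SL_{k−1}, respectively Sp_{2k−2}, by a unipotent group. By transitivity of L′, the quotient L_μ/L′_μ ≅ L/L′ is a torus. Thus H₂ is special. It is observable because H₁/H₂ = M∖{0} is quasi-affine.

Choose a G-module V₁ with an H₁-equivariant surjection V₁ → M. Then

$$O\times V_1\longrightarrow G/H_1\times V_1\cong G\times^{H_1}V_1\longrightarrow G\times^{H_1}M$$

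is an equivariant tower. Its restriction over the open orbit G/H₂ of the last space contradicts minimality. So H₁ is connected and solvable.

**Step 2. A big cell.** Choose a Borel subgroup B ⊃ H₁ and maximal tori T₁ ⊂ H₁ and T₀ ⊂ B with T₁ ⊂ T₀. Take a Levi subgroup of G containing T₀. Let U⁻ be its maximal unipotent subgroup that is normalized by T₀ and opposite to B.

Multiplication U⁻×B → G is an open embedding. So

$$C=U^-B/H_1\cong U^-\times B/H_1$$

is a T₀-stable open subset of G/H₁. The projection B → T₀ induces a T₀-equivariant map C → T₀/T₁. Its fibre over the identity is U⁻×R_u(B)/R_u(H₁), which is an affine space.

Let U ⊂ O be the preimage of C. The fibre of U → T₀/T₁ over the identity is a tower over an affine space, so it is some A^m.

Since T₁ is connected, T₀ = T₁×T for a subtorus T. Then T maps isomorphically onto T₀/T₁, and the action map T×A^m → U is an isomorphism. Theorem C applies to X×V. Hence X is stably flexible. ∎

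## 6. Why arbitrary stabilizers are harder

The Beckmann–Black problem (see [11]) asks whether every Galois extension of a field k with group Γ is a fibre, over a k-point, of a geometrically connected ramified Γ-cover of the line over k. To my knowledge it is open for general fields containing ℂ.

**Proposition 5.** *Let K = ℂ. Suppose that every normal affine variety with a dense orbit of a semisimple group is stably flexible. Then the Beckmann–Black problem has a positive answer for every finite group Γ and every field k ⊃ ℂ.*

*Proof.* Embed Γ in SL_n with n ≥ 2. Let Y be a smooth projective equivariant compactification of O = SL_n/Γ, with an ample linearized line bundle L. Let X be the cone over Y×P¹ for L⊠O(1). It is normal, singular at the vertex, and has a dense orbit of SL_n×SL₂.

By hypothesis, there are N and LNDs ∂₁,…,∂_l spanning all tangent spaces of 𝒳 = X_reg×A^N. Put

$$\psi_1(\xi,\tau)=\exp(\tau_1\partial_1)\cdots\exp(\tau_l\partial_l)\,\xi.$$

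We may assume that k is finitely generated over ℂ. Since H¹(k,SL_n) is trivial, the given extension is the fibre of SL_n → O over some y ∈ O(k). The map 𝒳 → Y is Zariski locally trivial, so y lifts to a point ξ ∈ 𝒳(k).

Extend scalars to the algebraic closure of k. Identify this field abstractly with ℂ and use the classical topology. Choose finitely many loops in O, based at y, whose monodromies generate Γ. The smooth projective unirational variety Y is simply connected [20]. So these loops lift to null-homotopic loops in 𝒳 based at ξ.

We now use Gromov's composed sprays [14]. Each map ψ₁(η,·) is a submersion at 0. Hence there is a continuous function τ, defined near the diagonal of 𝒳×𝒳, with

$$\psi_1(\eta,\tau(\eta,\eta'))=\eta',\qquad \tau(\eta,\eta)=0.$$

Subdivide the null-homotopies into M sufficiently small steps. Our loops then lift to loops based at 0 under the M-fold iterate of ψ₁ starting at ξ.

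Composing this iterate with 𝒳 → Y gives a k-morphism ψ: A^{lM} → Y with ψ(0) = y. The pulled-back Γ-cover of ψ⁻¹(O) has full monodromy, so it is geometrically connected. By Zariski's theorem on fundamental groups, it stays geometrically connected on a general line through 0. Such a line can be chosen over the infinite field k. The fibre over 0 is the given extension. ∎
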